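\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[a4paper,margin=25mm]{geometry}
\usepackage[authoryear]{natbib}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem*{assumption}{Assumption}
\newtheorem{remark}{Remark}[section]
\newtheorem*{notation}{Notation}
\newtheorem*{organization}{Organization}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb{E}}
\newcommand{\I}{\mathbb{I}}
\newcommand{\p}{\mathbb{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\dtv}{d_{\mathrm{TV}}}
\DeclareMathOperator{\Var}{Var}
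\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\osc}{osc}

\begin{document}
\title{\bfseries Cram\'er's theorem and complete analyticity\\
for Gibbs measures with bounded susceptibility}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent We prove Cram\'er's moderate deviation theorem, with the complete Cram\'er series and in the full range $x\leq c\sqrt n$, for Gibbs measures whose two-point function is summable under every conditioning. The interaction may couple any fixed number of spins and need only be absolutely summable. No assumption is made on degrees, range, geometry or signs, and the interaction need not be small. The underlying result is that this covariance bound, at a single value of the parameters, is equivalent to a zero-free neighborhood for the partition functions that is uniform in the volume. This carries the complete analyticity theorem of Dobrushin and Shlosman from finite-range lattice systems to all summable interactions of bounded order. Applications include analyticity throughout Dobrushin's uniqueness region for interactions of infinite range, and full Cram\'er expansions for exponential random graphs and for Ising and Curie--Weiss models.
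\end{abstract}

\section{Introduction}

Consider a standardized statistic $W$ of a large random system. We want to know $\p(W>x)$ up to a small relative error, for $x$ as large as possible. If $W$ is the standardized sum of $n$ i.i.d.\ variables with an exponential moment, the answer goes back to \citet{C1938} (see also \citealp{P1975,S1966}). With $\Phi$ the standard normal distribution function,
\begin{equation}\label{intro-cramer}
 \frac{\p(W>x)}{1-\Phi(x)}
 =e^{\Theta(x)}\left[1+O\left(\frac{1+x}{\sqrt n}\right)\right],
 \qquad 0\leq x\leq c\sqrt n.
\end{equation}
The exponent is a convergent power series in which every cumulant $\Gamma_r$ of $W$ appears:
\begin{equation}\label{intro-series}
 \Theta(x)=\frac{\Gamma_3x^3}{6}+\frac{\Gamma_4-3\Gamma_3^2}{24}x^4+\cdots.
\end{equation}
Without the exponent, the approximation is useful up to $x$ of order $n^{1/6}$. The first term of \eqref{intro-series} extends this to $n^{1/4}$, and the second to $n^{3/10}$.

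Under dependence, Stein's method has produced these terms one at a time. \citet{CFS2013} reached the scale $n^{1/6}$ for several models, and \citet{FLS2020} reached $n^{1/4}$ for local statistics. \citet{LLL2026}, whose paper is the starting point of the present work, showed that a Stein identity of order $m$ yields the expansion to order $m$. They constructed such identities for locally dependent sums, for combinatorial sums and for the Curie--Weiss model, where they reached $n^{3/10}$. Each further order requires a new identity, and no fixed order gives \eqref{intro-cramer}. One would like a single low-order condition that yields all orders at once, for short-range and mean-field dependence alike.

It is classical that \eqref{intro-cramer} follows from a bound on the logarithm of the moment generating function in a complex disc (\citealp{S1966}; see \citealp{DJS2022} for a survey). Such bounds are available for dependency graphs \citep{FMN2016}. For a Gibbs measure they amount to the absence of complex zeros of the partition function, and are usually obtained from the theorem of \citet{LY1952} or from expansions in a small parameter \citep{GM1968,I1976,DF2019}. The general theory is due to \citet{DS1987}, who showed for finite-range interactions on $\mathbb Z^d$ that absence of zeros is equivalent to a mixing condition. Their proof uses the geometry of the lattice. On general graphs, \citet{AASV2021} and \citet{CLV2024} proved that absence of zeros bounds the total influence of one spin on the others, the quantity behind spectral independence \citep{ALO2020}. Results in the opposite direction are recent. \citet{LWYY2025} lifted certain analyses of Markov chains to the complex plane. The closest work is that of \citet{SS2026}, who derived absence of zeros on graphs of bounded degree from coupling independence, a condition that implies bounded total influence. They also report independent work to the same effect by Liu, Wang, Yin, Yoshida, Yu and Zhang. \citet{GJMPPS2026} obtained it from spatial mixing for repulsive point processes with exponentially decaying potentials.

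Our main result, Theorem~\ref{thm-zero}, needs no geometry. It concerns any finite spin system with an absolutely summable interaction of bounded order. If the conditional covariance matrices of the spins have bounded row sums, then the partition function has no zeros under small complex perturbations of the interaction, and conversely. Theorem~\ref{thm-cramer} deduces \eqref{intro-cramer} for sums of local functions. Thus a bound on second cumulants of single spins controls the cumulants of all orders of all such sums.

The first difficulty is the complex perturbation itself. At bounded degree one can surround a site by a separating set of bounded size, on which the perturbation can be linearized. In a mean-field model every separating set has order $n$ sites. We instead switch the spins on gradually, as in the field dynamics of \citet{CFYZ2021}. The ratios of partition functions then solve an evolution equation. Its coefficients are complex, but it can be written as a Markov generator with positive rates plus a transport term in the complex directions, and so it obeys a maximum principle on shrinking polydiscs. The covariances solve a Riccati equation, as in stochastic localization \citep{CE2022,BBD2024}. The use of shrinking domains is borrowed from the persistence of analyticity for the Euler equation \citep{BB1977}.

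The second difficulty is that the hypothesis holds at one value of the parameters, and may fail while the spins are being switched on. We therefore split the sites into boundedly many classes, each of which influences itself only weakly, and switch on one class at a time. Partitions into weakly interacting classes were used for mixing times by \citet{CF2025}. Here the partition must control the \emph{influences}, for all conditionings simultaneously. The key estimate is Proposition~\ref{prop-localization}: up to an arbitrarily small error, all influences are dominated by one fixed matrix built from the interaction. Its proof reveals a random set of spins and averages over nested sets adapted to the revealed set. Averaging over spheres plays a similar role at bounded degree in \citet{CFGZZ2025}.

The applications concern Dobrushin's uniqueness region, exponential random graphs and Ising models. For the Curie--Weiss model with $\beta<1$, the expansion holds up to order $\sqrt n$ and survives arbitrary small many-body perturbations.

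\begin{notation}
The letters $C$ and $c$ denote positive constants that depend only on the parameters $q,k,K,\chi$ of Section~\ref{sec2}, unless we say otherwise. The same applies to the constants implicit in $O(\cdot)$. We write $\#A$ for cardinality, $\I(\cdot)$ for an indicator and $\dtv$ for total variation distance. Inequalities between vectors or matrices are entrywise.
\end{notation}

\begin{organization}
Section~\ref{sec2} contains the two main theorems and Section~\ref{sec3} the applications. In Section~\ref{sec4} we state the auxiliary estimates and derive the main theorems from them. The applications are proved in Section~\ref{sec5}, and the auxiliary estimates in Section~\ref{sec6}.
\end{organization}

\section{Main results}\label{sec2}

Let $V$ be a set of $n$ sites and let $\cS=\{0,\ldots,q-1\}$, $q\geq2$. For $\sigma\in\cS^V$, let $\sigma^{v,b}$ be $\sigma$ with the spin at $v$ set to $b$. An \emph{interaction of order $k$} is a family $J=(J_A)$ of functions $J_A\colon\cS^A\to\mathbb C$, indexed by the nonempty sets $A\subset V$ with $\#A\leq k$. Put
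\[
 H_J(\sigma)\coloneqq\sum_AJ_A(\sigma_A),\qquad
 \|J\|_v\coloneqq\sum_{A\ni v}\|J_A\|_\infty,\qquad
 \|J\|\coloneqq\max_{v\in V}\|J\|_v.
\]
For $\Lambda\subset V$ and $\xi\in\cS^V$, define
\[
 Z_\Lambda^\xi(J)\coloneqq\sum_{\sigma=\xi\text{ off }\Lambda}e^{H_J(\sigma)},\qquad
 \langle g\rangle_{\Lambda,J}^\xi\coloneqq\frac1{Z_\Lambda^\xi(J)}
 \sum_{\sigma=\xi\text{ off }\Lambda}g(\sigma)e^{H_J(\sigma)},
\]
the latter when $Z_\Lambda^\xi(J)\neq0$. For real $J$, this is the expectation $\E_\Lambda^\xi g$ under the conditional Gibbs measure $\p_\Lambda^\xi$. We omit $\Lambda$ and $\xi$ when $\Lambda=V$.

Our first assumption bounds the total interaction felt by each site.

\begin{assumption}[A1]
The interaction $J$ is real, has order $k$, and satisfies $\|J\|\leq K$ for some $K\geq1$.
\end{assumption}

The second bounds the susceptibility under every conditioning.

\begin{assumption}[A2]
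For all $\Lambda\subset V$, $\xi\in\cS^V$, $u\in\Lambda$ and $a\in\cS$,
\[
 \sum_{v\in\Lambda}\sum_{b\in\cS}
 \bigl|\Cov_\Lambda^\xi\{\I(\sigma_u=a),\I(\sigma_v=b)\}\bigr|\leq\chi.
\]
\end{assumption}

\noindent Neither $K$ nor $\chi$ has to be small, and a site may interact with all the others.

\begin{theorem}\label{thm-zero}
{\rm (i)} Assume {\rm (A1)} and {\rm (A2)}. There are $\varepsilon\in(0,1]$ and $C$, depending only on $q,k,K,\chi$, with the following property. For all $\Lambda$ and $\xi$, every complex interaction $U$ of order $k$ with $\|U\|\leq\varepsilon$, and every function $g$ of at most $k$ spins,
\begin{equation}\label{zero-free}
 Z_\Lambda^\xi(J+U)\neq0,\qquad
 \bigl|\langle g\rangle_{\Lambda,J+U}^\xi\bigr|\leq C\|g\|_\infty.
\end{equation}

{\rm (ii)} Conversely, let $J$ be real and $0<\varepsilon\leq1$. If $Z_\Lambda^\xi(J+U)\neq0$ for all $\Lambda$, $\xi$ and all complex $U$ of order one with $\|U\|\leq\varepsilon$, then {\rm (A2)} holds with $\chi=2\varepsilon^{-2}+1$.
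\end{theorem}

Part (i) is the new result. Part (ii) is essentially that of \citet{AASV2021} and \citet{CLV2024}, and we include its short proof.

Now let $f$ be a real interaction of order $k$, which serves as an observable. Define
\[
 F\coloneqq H_f(\sigma),\qquad B^2\coloneqq\Var F,\qquad
 D\coloneqq\sum_{v\in V}\|f\|_v^2,\qquad W\coloneqq\frac{F-\E F}{B},
\]
where we assume $B>0$. Let $\psi(z)\coloneqq\log\E e^{zW}$ and $\Gamma_r\coloneqq\psi^{(r)}(0)$.

\begin{theorem}\label{thm-cramer}
Assume {\rm (A1)} and {\rm (A2)}. There is $c>0$ such that, with $\Delta\coloneqq cB^3/(\|f\|D)$,
\begin{equation}\label{cumulant-BE}
 |\Gamma_r|\leq\frac{(r-3)!}{\Delta^{r-2}}\quad(r\geq3),\qquad
 \sup_{x\in\mathbb R}|\p(W\leq x)-\Phi(x)|\leq\frac C\Delta.
\end{equation}
For $0\leq x\leq\Delta/4$, the equation $\psi'(\lambda)=x$ has a unique solution $\lambda\in[0,2x]$, and
\begin{equation}\label{cramer}
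 \frac{\p(W>x)}{1-\Phi(x)}
 =e^{\Theta(x)}\left[1+O\left(\frac{1+x}{\Delta}\right)\right],\qquad
 \Theta(x)\coloneqq\psi(\lambda)-\lambda x+\frac{x^2}2.
\end{equation}
The function $\Theta$ is holomorphic in $|x|<\Delta/4$, where $|\Theta(x)|\leq C|x|^3/\Delta$.
\end{theorem}

If $\|f\|\leq1$ and $B^2$ has order $n$, then $\Delta$ has order $\sqrt n$ and \eqref{cramer} is \eqref{intro-cramer}. For sums of single-site functions no assumption on the variance is needed.

\begin{corollary}\label{cor-linear}
Assume {\rm (A1)} and {\rm (A2)}, and let $F=\sum_vf_v(\sigma_v)$ with $|f_v|\leq1$. Then \eqref{cumulant-BE} and \eqref{cramer} hold with $\Delta=cB$.
\end{corollary}

\begin{remark}
The range and the error have the optimal order, as the binomial distribution shows. The Taylor series of $\Theta$ is \eqref{intro-series}. By Cauchy's estimate, truncating it after $x^m$ changes the exponent by at most $C_mx^{m+1}/\Delta^{m-1}$ for $x\leq\Delta/8$. Hence Theorem~\ref{thm-cramer} contains the expansions of every fixed order.
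\end{remark}

\begin{remark}\label{rem-open}
Condition (A2) is stable. If $J'$ is real of order $k$ and $\|J'\|\leq\varepsilon/2$, the two parts of Theorem~\ref{thm-zero} show that $J+J'$ satisfies (A2) with $\chi=8\varepsilon^{-2}+1$. Under (A1), condition (A2) is the $\ell^\infty$ form of spectral independence, and it follows from coupling independence. So for bounded interactions Theorem~\ref{thm-zero} both weakens the coupling hypothesis of \citet{SS2026} and removes the bound on the degree.
\end{remark}

\begin{remark}
Condition (A2) alone does not even give a central limit theorem. Let $\sigma$ be uniform on $\{\sigma\in\{0,1\}^n:\sum_v\sigma_v\leq n/2\}$. Under any admissible conditioning, the free spins are exchangeable and their sum is a truncated binomial variable. By log-concavity, lowering the truncation level by one lowers the mean by at most one, which gives (A2) with $\chi=1$. Yet the limit law of the sum is half-normal. Some restriction on the order is also needed, since analyticity can fail at arbitrarily high temperature for summable interactions of unbounded order \citep{DM1988}.
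\end{remark}

\begin{remark}
We do not treat hard constraints, which \citet{SS2026} allow, nor continuous spins or permutation statistics. Our constants deteriorate very quickly as $\chi$ grows, so the theorems give no useful information inside critical windows.
\end{remark}

\section{Applications}\label{sec3}

We apply the theorems in three settings. In each of them it is enough to bound two-point functions.

\subsection{Dobrushin's uniqueness region}

Let $\pi_u^\xi$ be the law of $\sigma_u$ under $\p_{\{u\}}^\xi$. Let $\alpha_{uv}$ be the maximum of $\dtv(\pi_u^\xi,\pi_u^{\xi'})$ over $\xi,\xi'$ that differ only at $v$.

\begin{theorem}\label{thm-dobrushin}
Assume {\rm (A1)}, and suppose that one of the following holds for some $\gamma\in(0,1]$:
\begin{enumerate}
\item[{\rm (a)}] $\sum_v\alpha_{uv}\leq1-\gamma$ for every $u$;
\item[{\rm (b)}] $\sum_u\dtv(\pi_u^\xi,\pi_u^{\xi'})\leq1-\gamma$ whenever $\xi$ and $\xi'$ differ at one site.
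\end{enumerate}
Then {\rm (A2)} holds with $\chi=2q/\gamma$. Consequently, \eqref{zero-free}--\eqref{cramer} hold with constants depending only on $q,k,K,\gamma$.
\end{theorem}

Condition (a) is that of \citet{D1970}. Condition (b) says that the Glauber dynamics, which supplies the usual exchangeable pair for spin systems, contracts the Hamming distance.

\begin{corollary}\label{cor-pressure}
Let $J$ be a real translation-invariant interaction of order $k$ on $\mathbb Z^d$ with $\|J\|<\infty$. Suppose that its Gibbs distributions in the boxes $[-N,N]^d$, with a fixed boundary condition, satisfy {\rm (A2)} with a common $\chi$. Then the pressure extends holomorphically to a ball around $J$ in the Banach space of complex translation-invariant interactions of order $k$. This holds in particular whenever $J$ satisfies Dobrushin's condition.
\end{corollary}

\begin{remark}
In Dobrushin's region, \citet{G1981} proved that the pressure is twice continuously differentiable. Analyticity was known for finite range \citep{DS1987} and under stronger smallness conditions \citep{I1976}. To our knowledge it is new in the whole region for infinite range. \citet{LWYY2025} record a question of Barvinok on deriving absence of zeros from the rapid mixing of Markov chains. Theorem~\ref{thm-dobrushin}(b) does this for contractive Glauber dynamics at any degree.
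\end{remark}

\subsection{Exponential random graphs}

Let $V$ be the set of pairs in $\{1,\ldots,N\}$, and identify $\sigma\in\{0,1\}^V$ with a graph. For a graph $G$ with $v(G)$ vertices and $e(G)\geq1$ edges, let $T_G(\sigma)$ be $N^{2-v(G)}$ times the number of injective homomorphisms from $G$ to $\sigma$. Fix graphs $G_1,\ldots,G_s$ and real numbers $\beta_1,\ldots,\beta_s$. The exponential random graph model gives $\sigma$ probability proportional to $\exp\{\sum_l\beta_lT_{G_l}(\sigma)\}$.

\begin{theorem}\label{thm-ergm}
Suppose that $\sum_l|\beta_l|e(G_l)\{e(G_l)-1\}<2$. Fix a graph $G$ with at least one edge, and let $W$ be the standardization of $T_G(\sigma)$. Then, for $N\geq v(G)$, \eqref{cumulant-BE} and \eqref{cramer} hold with $\Delta=cN$. The constants depend only on $G$ and on the $G_l$ and $\beta_l$.
\end{theorem}

\begin{remark}
\citet{FLSZ2024} proved central limit theorems for these counts by Stein's method, in the larger subcritical region when the interaction is ferromagnetic. Theorem~\ref{thm-ergm} allows either sign. It gives the Berry--Esseen rate $N^{-1}$, and tail asymptotics for deviations up to a constant multiple of the mean.
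\end{remark}

\subsection{Ising and Curie--Weiss models}

Relabel the spins as $\pm1$, and let
\begin{equation}\label{ising}
 H_J(\sigma)=\sum_{\{u,v\}}J_{uv}\sigma_u\sigma_v+\sum_vh_v\sigma_v,\qquad J_{uv}\geq0,\quad h_v\in\mathbb R.
\end{equation}
Let $\chi_0$ be the maximum over $u$ of $\sum_v\E\sigma_u\sigma_v$, computed with all fields $h_v$ set to zero.

\begin{theorem}\label{thm-ising}
Let $k\geq2$, and suppose that \eqref{ising} satisfies $\|J\|\leq K$ and $\chi_0\leq\chi$. There is $\varepsilon'>0$, depending only on $k,K,\chi$, such that \eqref{zero-free}--\eqref{cramer} hold for $J+J'$ whenever $J'$ is real of order $k$ and $\|J'\|\leq\varepsilon'$. For the magnetization $\sum_v\sigma_v$ one may take $\Delta=c\sqrt n$.
\end{theorem}

\begin{remark}
For summable translation-invariant couplings on $\mathbb Z^d$, the quantity $\chi_0$ is bounded at every temperature above the critical one \citep{ABF1987}. Analyticity in that regime was proved for finite range by \citet{O2020}. For the Curie--Weiss model, $J_{uv}=\beta/n$ and condition (a) of Theorem~\ref{thm-dobrushin} holds when $\beta<1$. The range $n^{3/10}$ of \citet{LLL2026} thus becomes $\sqrt n$, also for nonlinear statistics and in the presence of $J'$. Their theorem covers $\beta\geq1$ with a nonzero field as well, where (A2) can fail. For the magnetization, that case is accessible through the Lee--Yang theorem.
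\end{remark}

\section{Proofs of Theorems \ref{thm-zero} and \ref{thm-cramer}}\label{sec4}

The auxiliary estimates below are proved in Section~\ref{sec6}. The first group concerns the real measure and produces the partition of $V$. The second group concerns complex parameters. We assume (A1) and (A2) unless we say otherwise.

Changing one spin changes $H_J$ by at most $2K$, so each value of a free spin has conditional probability at least $(qe^{2K})^{-1}$. Suppose that $\xi$ and $\xi'$ differ only at a site $v\notin\Lambda$. Then $\p_\Lambda^\xi$ and $\p_\Lambda^{\xi'}$ arise from $\p_{\Lambda\cup\{v\}}^\xi$ by conditioning on $\sigma_v$, and (A2) gives
\begin{equation}\label{influence}
 \sum_{u\in\Lambda}\dtv\{\p_\Lambda^\xi(\sigma_u\in\cdot),\p_\Lambda^{\xi'}(\sigma_u\in\cdot)\}
 \leq\eta\coloneqq qe^{2K}\chi.
\end{equation}
For $G\colon\cS^V\to\mathbb R$, let $\osc_vG$ be the largest change in $G$ caused by changing $\sigma_v$. Define the influence of $v$ on $G$ by
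\[
 \varphi_v(G;\Lambda)\coloneqq\max\bigl\{|\E_{\Lambda'}^\xi G-\E_{\Lambda'}^{\xi'}G|:
 \Lambda'\subset\Lambda\setminus\{v\},\ \xi,\xi'\text{ differ only at }v\bigr\},
\]
and put $\varphi(G)\coloneqq\max_v\varphi_v(G;V)$. Our first estimate extends \eqref{influence} to Lipschitz functions that ignore a random set of spins.

\begin{lemma}[Revealing a random set]\label{lem-reveal}
Let $\xi,\xi'$ differ only at $v\notin\Lambda$. For each $T\subset\Lambda$, let $G_T$ be a real function that does not depend on $\sigma_T$ and satisfies $\osc_wG_T\leq1$ for all $w\in\Lambda\cup\{v\}$. Let $T$ contain each site of $\Lambda$ independently with probability $\theta\in(0,1]$, and write $\mathbf E$ for the expectation over $T$. Then
\[
 \bigl|\mathbf E(\E_\Lambda^\xi G_T-\E_\Lambda^{\xi'}G_T)\bigr|\leq\theta^{-\eta}.
\]
\end{lemma}

We call the elements of $\cP\coloneqq V\times\{1,\ldots,q-1\}$ \emph{particles}, and regard the spin $0$ as an empty site. The weight for inserting the particle $j=(w,b)$ is
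\[
 h_j(\sigma)\coloneqq\exp\{H_J(\sigma^{w,b})-H_J(\sigma^{w,0})\}\in[e^{-2K},e^{2K}].
\]

\begin{lemma}[Influence on insertion weights]\label{lem-insertion}
If $s_j\in[-1,1]$ for all $j\in\cP$, then $\varphi(\sum_js_jh_j)\leq C$.
\end{lemma}

To locate the influences, we use the symmetric matrices
\[
 P_{uv}\coloneqq2e^{6K}\,\I(u\neq v)\sum_{A\ni u,v}\|J_A\|_\infty,\qquad Q\coloneqq I+P.
\]
The row sums of $P$ are at most $K_1\coloneqq2kKe^{6K}$, which is not small.

\begin{lemma}[One-step inequality]\label{lem-step}
For all $G$, $\Lambda$ and $v$,
\[
 \varphi_v(G;\Lambda)\leq\osc_vG+\sum_{u\in\Lambda\setminus\{v\}}P_{vu}\,\varphi_u(G;\Lambda\setminus\{v\}).
\]
\end{lemma}

Iterating this inequality gives a divergent series. Combined with Lemma~\ref{lem-reveal}, however, it shows that boundedly many steps account for almost all of the influence.

\begin{proposition}[Localization of influences]\label{prop-localization}
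For every $\delta>0$ there are $m$ and $L$, depending only on $q,k,K,\chi,\delta$, such that every $G$ with $\varphi(G)\leq1$ satisfies
\[
 \varphi_v(G;V)\leq\delta+L\sum_{u\in V}(Q^m)_{vu}\osc_uG,\qquad v\in V.
\]
\end{proposition}

The matrix $Q^m$ does not depend on the conditioning. One partition therefore serves for all conditionings.

\begin{proposition}[Partition into weakly interacting classes]\label{prop-partition}
For every $\delta>0$ there are $M$, depending only on $q,k,K,\chi,\delta$, and a partition $V=V_1\cup\cdots\cup V_M$ with the following property. If $v\in V_\nu$, $v\notin\Lambda$, and $\xi,\xi'$ differ only at $v$, then
\[
 \sum_{w\in V_\nu\setminus\{v\}}\sum_{b=1}^{q-1}
 \bigl|\E_\Lambda^\xi h_{(w,b)}-\E_\Lambda^{\xi'}h_{(w,b)}\bigr|\leq\delta.
\]
\end{proposition}

We turn to complex parameters. Identify a configuration with its set of particles. For $\tau\in\cS^V$ and activities $z\in\mathbb C^{\cP}$, define
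\[
 \cZ^\tau(z,U)\coloneqq\sum_{\sigma\supset\tau}e^{H_{J+U}(\sigma)}\prod_{j\in\sigma\setminus\tau}z_j.
\]
A particle $j$ is \emph{vacant} in $\tau$ if its site has spin $0$ in $\tau$, and then $\tau+j$ denotes the configuration with $j$ added. If $j$ is not vacant, we put $\cZ^{\tau+j}\coloneqq0$. Thus $\partial_j\cZ^\tau=\cZ^{\tau+j}$, where $\partial_j=\partial/\partial z_j$. Where no $\cZ^\tau$ vanishes, set
\[
 R_j^\tau\coloneqq\frac{\cZ^{\tau+j}}{\cZ^\tau},\qquad
 \Psi_{ij}^\tau\coloneqq R_j^{\tau+i}-R_j^\tau\quad(i\text{ vacant in }\tau).
\]
Since $\partial_jR_i^\tau=\cZ^{\tau+i+j}/\cZ^\tau-R_i^\tau R_j^\tau$, we have
\begin{equation}\label{derivative}
 \partial_jR_i^\tau=R_j^\tau(R_i^{\tau+j}-R_i^\tau)\quad(j\text{ vacant}),\qquad
 \partial_jR_i^\tau=R_i^\tau\Psi_{ij}^\tau\quad(i\text{ vacant}).
\end{equation}
For $z\in[0,1]^{\cP}$ and a vacant $j=(w,b)$, the ratio $R_j^\tau(z,0)$ is the mean of $\I(\sigma_w=0)h_j$ under the weights defining $\cZ^\tau(z,0)$. The event $\sigma_w=0$ has probability at least $(qe^{2K})^{-1}$ under these weights. With $\kappa\coloneqq qe^{4K}$, it follows that
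\begin{equation}\label{real-bounds}
 R_j^\tau(z,0)\geq\kappa^{-1}\quad(j\text{ vacant}),\qquad
 \sum_{b=1}^{q-1}R_{(w,b)}^\tau(z,0)\leq\kappa.
\end{equation}
We call $z\in[0,1]^{\cP}$ \emph{$\rho$-regular} if, whenever $\|y\|_\infty\leq\rho$ and $\|U\|\leq\rho$,
\[
 \cZ^\tau(z+y,U)\neq0,\qquad
 |R_j^\tau(z+y,U)-R_j^\tau(z,0)|\leq\frac1{4\kappa}\qquad\text{for all }\tau,j.
\]
The starting point is a low-activity estimate of the type proved by \citet{GM1968}.

\begin{lemma}[Small activities]\label{lem-small}
The point $z=0$ is $\rho_0$-regular for some $\rho_0>0$ depending only on $q,k,K$.
\end{lemma}

The next result switches on a whole class. Its smallness condition does not involve the current radius $\rho$, which is why it can be iterated.

\begin{proposition}[Continuation in the activities]\label{prop-continuation}
Let $\cP'$ be the set of particles at the sites of some $V'\subset V$. Let $z$ be $\rho$-regular and vanish on $\cP'$. Suppose that, for every $\tau$ and every $i\in\cP'$ vacant in $\tau$,
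\begin{equation}\label{weak}
 \sum_{j\in\cP'\text{ not at the site of }i}|\Psi_{ij}^\tau(z,0)|\leq\frac{e^{-8\kappa}}4.
\end{equation}
Then $z+\mathbf 1_{\cP'}$ is $\rho'$-regular for some $\rho'>0$ depending only on $\rho$ and $\kappa$.
\end{proposition}

The last estimate is a version of the classical result of \citet{S1966}.

\begin{proposition}[Exponential tilting]\label{prop-tilt}
Let $W$ be any random variable with mean zero and variance one. Suppose that $\psi(z)=\log\E e^{zW}$ is holomorphic near the disc $|z|\leq\Delta$, and that $|\psi'''|\leq1/\Delta$ on this disc. Then the conclusions of Theorem~\ref{thm-cramer} hold for this $\Delta$, with absolute constants.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm-zero}]
(i) Fixing the spins outside $\Lambda$ turns $J$ and $U$ into interactions on $\Lambda$, up to additive constants. This does not increase their order or norm, and it preserves (A2). We may therefore take $\Lambda=V$.

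Take the partition of Proposition~\ref{prop-partition} with $\delta=e^{-8\kappa}/4$. Let $z^\nu$ equal one on the particles at $V_1\cup\cdots\cup V_\nu$ and zero elsewhere. We check \eqref{weak} for $z=z^{\nu-1}$ and $V'=V_\nu$. Given $\tau$, let $\Lambda$ be the set of sites in $V_1\cup\cdots\cup V_{\nu-1}$ at which $\tau$ vanishes. For vacant $i,j\in\cP'$ at different sites,
\[
 R_j^\tau(z^{\nu-1},0)=\E_\Lambda^\tau h_j,\qquad
 R_j^{\tau+i}(z^{\nu-1},0)=\E_\Lambda^{\tau+i}h_j.
\]
If $j$ is not vacant in $\tau$, then $\Psi_{ij}^\tau=0$. Hence \eqref{weak} follows from Proposition~\ref{prop-partition}.

By Lemma~\ref{lem-small} and $M$ applications of Proposition~\ref{prop-continuation}, the point $z^M=\mathbf 1$ is $\varepsilon$-regular, where $\varepsilon\in(0,1]$ depends only on $q,k,K,\chi$. In particular, $Z(J+U)=\cZ^\varnothing(\mathbf 1,U)\neq0$ for $\|U\|\leq\varepsilon$. Moreover,
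\[
 \langle\I(\sigma\supset\tau)\rangle_{J+U}=\frac{\cZ^\tau(\mathbf 1,U)}{\cZ^\varnothing(\mathbf 1,U)}
\]
is a product of one ratio for each particle of $\tau$, and each ratio has modulus at most $2\kappa$. Using $\I(\sigma_w=0)=1-\sum_{b\geq1}\I(\sigma_w=b)$, we can write a function $g$ of $k$ spins as a combination of such indicators with at most $k$ particles. The moduli of the coefficients sum to at most $q^{2k}\|g\|_\infty$. This proves \eqref{zero-free}.

(ii) Fix $\Lambda,\xi,u,a$. For $v\in\Lambda\setminus\{u\}$, let $s_v(b)$ be the sign of the covariance in (A2), and put $G=\sum_vs_v(\sigma_v)$. The function
\[
 m(z)\coloneqq\frac{\E_\Lambda^\xi\{\I(\sigma_u=a)e^{zG}\}}{\E_\Lambda^\xi e^{zG}}
\]
is holomorphic for $|z|\leq\varepsilon$. Adding the field $x\I(\sigma_u=a)$ shows that $1+(e^x-1)m(z)\neq0$ for $|x|\leq\varepsilon$. If $|m(z)|\geq2/\varepsilon$, then $x=\log\{1-1/m(z)\}$ contradicts this. So $|m|<2/\varepsilon$, and $|m'(0)|\leq2\varepsilon^{-2}$. Now $m'(0)$ is the part of the sum in (A2) with $v\neq u$, and the part with $v=u$ is at most one.
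\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-cramer}]
Put $a_v=\|f\|_v$. For each $A$ with $f_A\neq0$, choose a site $v(A)\in A$ at which $a_v$ is largest. Define $F_v=a_v^{-1}\sum_{A:v(A)=v}f_A$, with $F_v=0$ if $a_v=0$, so that $F=\sum_va_vF_v$. By \eqref{zero-free}, $|\langle F_v\rangle_{J+U}|\leq C$ for $\|U\|\leq\varepsilon$.

If $s_w\in\mathbb C$ and $|s_w|\leq1$, then $\sum_ws_wF_w=H_g$ for an interaction $g$ with $\|g\|\leq1$, because $a_{v(A)}\geq a_u$ for every $u\in A$. Let $\|U\|\leq\varepsilon/2$, and apply Cauchy's estimate to $x\mapsto\langle F_v\rangle_{J+U+xg}$ on $|x|\leq\varepsilon/2$. Optimizing over $s$ gives
\[
 \sum_w\bigl|\langle F_vF_w\rangle_{J+U}-\langle F_v\rangle_{J+U}\langle F_w\rangle_{J+U}\bigr|\leq C.
\]
This matrix is symmetric, so its quadratic form at $(a_v)$ has modulus at most $C\sum_va_v^2=CD$. Taking $U=zf/B$, we obtain
\[
 |\psi''(z)|\leq\frac{CD}{B^2},\qquad |z|\leq\frac{\varepsilon B}{2\|f\|}.
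\]
At $z=0$ this gives $B^2\leq CD$. On the disc of half the radius, Cauchy's estimate gives $|\psi'''|\leq C\|f\|D/B^3$. For small $c$, the number $\Delta=cB^3/(\|f\|D)$ is therefore at most $\varepsilon B/(4\|f\|)$, and $|\psi'''|\leq1/\Delta$ on $|z|\leq\Delta$. Proposition~\ref{prop-tilt} completes the proof.
\end{proof}

\section{Proofs of applications}\label{sec5}

Several of the applications need a lower bound for the variance, which we give first.

\subsection{A variance bound and the proof of Corollary \ref{cor-linear}}

\begin{lemma}\label{lem-variance}
Assume {\rm (A1)}. Let $g_v\colon\cS\to[-1,1]$, and put $X_v=g_v(\sigma_v)-\E\{g_v(\sigma_v)\mid\sigma_{V\setminus\{v\}}\}$. Then $\Var F\geq c\sum_v(\E FX_v)^2$ for every real function $F$.
\end{lemma}

\begin{proof}
Let $u\neq v$. Changing $\sigma_u$ changes the logarithms of the conditional probabilities at $v$ by at most $4\sum_{A\ni u,v}\|J_A\|_\infty$, so $\osc_uX_v\leq CP_{uv}$. As $X_u$ is orthogonal to all functions that do not depend on $\sigma_u$, we get $|\E X_uX_v|\leq CP_{uv}$. Hence $\E(\sum_vt_vX_v)^2\leq C\sum_vt_v^2$ for all real $t_v$. Take $t_v=\E FX_v$, and apply the Cauchy--Schwarz inequality to $\sum_vt_v^2=\Cov(F,\sum_vt_vX_v)$.
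\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-linear}]
Subtracting constants, we may assume that $f_v(0)=0$ and $\|f\|\leq2$. For $f_v\neq0$ take $g_v=f_v/\|f_v\|_\infty$. Then
\[
 \E FX_v=\frac{\E\Var\{f_v(\sigma_v)\mid\sigma_{V\setminus\{v\}}\}}{\|f_v\|_\infty}\geq c\|f_v\|_\infty.
\]
Lemma~\ref{lem-variance} gives $B^2\geq cD$, so $B^3/(\|f\|D)\geq cB$. The hypothesis of Proposition~\ref{prop-tilt} remains true when $\Delta$ is decreased, and the result follows.
\end{proof}

\subsection{Proofs of Theorem \ref{thm-dobrushin} and Corollary \ref{cor-pressure}}

\begin{proof}[Proof of Theorem \ref{thm-dobrushin}]
This is the usual comparison argument. Let $v\in\Lambda$, and let $\xi,\xi'$ differ only at $v$. Run the Glauber dynamics for $\p_{\Lambda\setminus\{v\}}^\xi$ and $\p_{\Lambda\setminus\{v\}}^{\xi'}$ together, updating the same site with an optimal coupling. Let $(\sigma,\sigma')$ be stationary for the joint chain, and let $p_u$ be the probability that $\sigma_u\neq\sigma_u'$. Then $p_v=1$, $p_u=0$ off $\Lambda$, and $p_u=\E\dtv(\pi_u^\sigma,\pi_u^{\sigma'})$ for $u\in\Lambda\setminus\{v\}$.

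Under (a), $p\leq\mathbf 1_{\{v\}}+\alpha p$, so $p_u\leq\alpha_{uv}^*$, where $\alpha^*=\sum_{\ell\geq0}\alpha^\ell$. The covariance in (A2) is then at most $\alpha_{uv}^*$ in modulus, and the whole sum is at most $q/\gamma$. Under (b), $\sum_{u\neq v}p_u\leq(1-\gamma)(1+\sum_{u\neq v}p_u)$, so $\sum_{u\neq v}p_u\leq1/\gamma$. The sum in (A2), based at $v$, is then at most $1+2/\gamma$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-pressure}]
Let $p_N(U)$ be the logarithm of the partition function of $J+U$ in the $N$th box, divided by the volume. Here only the terms that meet the box are included. By \eqref{zero-free}, $p_N$ is holomorphic for $\|U\|<\varepsilon$, and differentiating along the segment from $0$ to $U$ gives $|p_N(U)-p_N(0)|\leq C\|U\|$. For real $U$, the sequence $p_N(U)$ converges to the pressure. By Vitali's theorem, it converges on the intersection of the ball with every subspace spanned by finitely many real interactions. The limit is bounded and holomorphic on each such subspace, hence holomorphic on the ball. The last assertion follows from Theorem~\ref{thm-dobrushin}.
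\end{proof}

\subsection{Proof of Theorem \ref{thm-ergm}}

Each injective map from the vertices of $G$ to $\{1,\ldots,N\}$ contributes to $T_G$ a product of $e(G)$ spins, with coefficient $N^{2-v(G)}$. A given pair is the image of an edge under exactly $2e(G)(N-2)!/(N-v(G))!$ of these maps. Hence $T_G$ is an interaction of order $e(G)$ and norm at most $2e(G)$, and (A1) holds.

Write $\partial_uT_G=T_G(\sigma^{u,1})-T_G(\sigma^{u,0})$. The same count gives $\sum_{v\neq u}\osc_v\partial_uT_G\leq2e(G)\{e(G)-1\}$. The conditional log-odds at $u$ are $\sum_l\beta_l\partial_uT_{G_l}$, and the logistic function has Lipschitz constant $1/4$. Therefore
\[
 \sum_v\alpha_{uv}\leq\frac12\sum_l|\beta_l|e(G_l)\{e(G_l)-1\}<1,
\]
and Theorem~\ref{thm-dobrushin} applies. Finally, $\partial_uT_G\geq0$, and $\E\partial_uT_G\geq c$ because all conditional probabilities are bounded below. With $g_u(\sigma_u)=\sigma_u$ we have
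\[
 \E T_GX_u=\E\{\pi_u^\sigma(0)\pi_u^\sigma(1)\partial_uT_G\}\geq c.
\]
Lemma~\ref{lem-variance} gives $B^2\geq cN^2$. Since $D\leq CN^2$, we may take $\Delta=cN$.\qed

\subsection{Proof of Theorem \ref{thm-ising}}

\citet[Corollary~1.3]{DSS2023} proved that, for ferromagnetic couplings and arbitrary fields in $[-\infty,\infty]$, the covariance of $\sigma_u$ and $\sigma_v$ is at most the zero-field expectation of $\sigma_u\sigma_v$. This covariance is nonnegative by the FKG inequality. Conditioning on a spin amounts to an infinite field, so $J$ satisfies (A2) with constant $\chi_0$. By Remark~\ref{rem-open}, $J+J'$ also satisfies (A1) and (A2), with constants depending only on $k,K,\chi$. Theorems~\ref{thm-zero} and \ref{thm-cramer} now apply. For the magnetization, the proof of Corollary~\ref{cor-linear} gives $B^2\geq cn$.\qed

\section{Proofs of the auxiliary results in Section \ref{sec4}}\label{sec6}

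We use Gronwall's inequality in the following form. If $N$ is continuous on $[0,t_*]$ and
\[
 \limsup_{h\downarrow0}h^{-1}\{N(t)-N(t-h)\}\leq aN(t),\qquad0<t\leq t_*,
\]
then $N(t)\leq e^{at}N(0)$ on $[0,t_*]$.

\begin{proof}[Proof of Lemma \ref{lem-reveal}]
Reveal the spins of $\Lambda$ at independent exponential times, as in the coordinate-by-coordinate localization of \citet{CE2022}. For $\Lambda'\subset\Lambda$ and a configuration $\omega$ that agrees with $\xi$ off $\Lambda\cup\{v\}$, define
\[
 g_t(\Lambda',\omega)\coloneqq\sum_{T\subset\Lambda'}e^{-t\#T}(1-e^{-t})^{\#(\Lambda'\setminus T)}\,\E_{\Lambda'}^\omega G_T.
\]
Then $g_0(\Lambda',\omega)=G_{\Lambda'}(\omega)$. By the tower property,
\[
 \partial_tg_t(\Lambda',\omega)=\sum_{u\in\Lambda'}\sum_b\p_{\Lambda'}^\omega(\sigma_u=b)
 \{g_t(\Lambda'\setminus\{u\},\omega^{u,b})-g_t(\Lambda',\omega)\}.
\]
Let $N(t)$ be the maximum of $d_t(\Lambda',\omega,\omega')\coloneqq g_t(\Lambda',\omega)-g_t(\Lambda',\omega')$ over $\Lambda'\subset\Lambda$ and ordered pairs $\omega,\omega'$ that differ at one site of $(\Lambda\cup\{v\})\setminus\Lambda'$. We have $N(0)\leq1$, and
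\begin{align*}
 \partial_td_t(\Lambda',\omega,\omega')
 ={}&\sum_{u,b}\p_{\Lambda'}^\omega(\sigma_u=b)
 \{d_t(\Lambda'\setminus\{u\},\omega^{u,b},(\omega')^{u,b})-d_t(\Lambda',\omega,\omega')\}\\
 &+\sum_{u,b}\{\p_{\Lambda'}^\omega(\sigma_u=b)-\p_{\Lambda'}^{\omega'}(\sigma_u=b)\}
 \,g_t(\Lambda'\setminus\{u\},(\omega')^{u,b}).
\end{align*}
At a maximizer the first sum is nonpositive. In the second, the values of $g_t$ for fixed $u$ and varying $b$ differ by at most $N(t)$. By \eqref{influence}, that sum is at most $\eta N(t)$. Hence $N(t)\leq e^{\eta t}$, and we take $e^{-t}=\theta$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem-insertion}]
First let $G=\sum_\iota g_\iota$ be any finite sum in which $g_\iota$ depends only on the spins in a set $Y_\iota$. Given $\Lambda$, take $\theta=1/2$ and
\[
 G_T=\sum_{\iota:\,Y_\iota\cap T=\varnothing}2^{\#(Y_\iota\cap\Lambda)}g_\iota.
\]
Then $\mathbf EG_T=G$, so Lemma~\ref{lem-reveal} gives
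\begin{equation}\label{local-response}
 \varphi(G)\leq2^{\eta+1}\max_x\sum_{\iota:\,x\in Y_\iota}2^{\#Y_\iota}\|g_\iota\|_\infty.
\end{equation}

For $j=(w,b)$, write $h_j=\prod_{A\ni w}(1+g_{j,A})$, where $g_{j,A}$ depends only on $\sigma_A$ and
\[
 \|g_{j,A}\|_\infty\leq e^{2\|J_A\|_\infty}-1\leq2e^{2K}\|J_A\|_\infty.
\]
Expanding the products writes $\sum_js_jh_j$ as a sum indexed by a particle $j$ and a family of sets $A$ containing its site. We take $Y_\iota$ to be the union of the family. If $x\in Y_\iota$, then some member $A$ contains $x$, and there are at most $kq$ choices of $j$ for this $A$. With $C_1=2^{k+1}e^{2K}$, the sum in \eqref{local-response} is therefore at most
\[
 \sum_{A\ni x}kq\,C_1\|J_A\|_\infty\max_w\prod_{A'\ni w}(1+C_1\|J_{A'}\|_\infty)\leq kqC_1Ke^{C_1K}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem-step}]
Fix $\Lambda'\subset\Lambda\setminus\{v\}$ and $\xi'=\xi^{v,a}$, and put $h(\sigma)=\exp\{H_J(\sigma^{v,a})-H_J(\sigma)\}$. Then $\E_{\Lambda'}^{\xi'}G=\E_{\Lambda'}^\xi\{G(\sigma^{v,a})h(\sigma)\}/\E_{\Lambda'}^\xi h$. Since $h\geq e^{-2K}$,
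\[
 |\E_{\Lambda'}^{\xi'}G-\E_{\Lambda'}^\xi G|\leq\osc_vG+e^{2K}|\Cov_{\Lambda'}^\xi(G,h)|.
\]
Abbreviate $\varphi_u=\varphi_u(G;\Lambda\setminus\{v\})$. For $Y\subset\Lambda'$, any two values of $\E_{\Lambda'}^\xi(G\mid\sigma_Y)$ differ by at most $\sum_{u\in Y}\varphi_u$. Hence a function $g$ whose only free variables lie in $Y$ satisfies
\[
 |\Cov_{\Lambda'}^\xi(G,g)|\leq\|g\|_\infty\sum_{u\in Y}\varphi_u.
\]
Write $h=\prod_{A\ni v}(1+g_A)$, where $g_A$ depends only on $\sigma_A$ and $\|g_A\|_\infty\leq e^{2\|J_A\|_\infty}-1$. Expanding the product and applying the last bound to each term gives
\[
 |\Cov_{\Lambda'}^\xi(G,h)|
 \leq\prod_{A\ni v}(1+\|g_A\|_\infty)\sum_{A\ni v}\|g_A\|_\infty\sum_{u\in A\cap\Lambda'}\varphi_u
 \leq2e^{4K}\sum_{u\in\Lambda'}\varphi_u\sum_{A\ni u,v}\|J_A\|_\infty.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop-localization}]
Fix $\Lambda$, a site $v\notin\Lambda$, and $\xi,\xi'$ that differ only at $v$. We must bound $\mathsf d(G)\coloneqq\E_\Lambda^\xi G-\E_\Lambda^{\xi'}G$. Let $o$ be the vector $(\osc_uG)_{u\in V}$. Put $\theta=1/(2K_1)$, and choose $\gamma\in(0,1]$ and an integer $N$ with $\theta^{-\eta}(\gamma+1/N)\leq\delta/2$. Let $T\subset\Lambda$ be the random set of Lemma~\ref{lem-reveal}, and write $\mathbf P$ for its law.

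\smallskip\noindent\textit{Step 1.}\quad We replace $G$ by a function with the same value of $\mathsf d$ and small oscillations. Define increasing random sets by $S_0=\varnothing$ and
\[
 \Lambda_r\coloneqq T\cup(S_r\cap\Lambda),\qquad
 S_{r+1}\coloneqq S_r\cup\{u\in V:\varphi_u(G;\Lambda_r)>\gamma\}.
\]
The function $G_{T,r}(\sigma)\coloneqq\E_{\Lambda_r}^\sigma G$ does not depend on $\sigma_T$. Since $\Lambda_r\subset\Lambda$, it satisfies $\mathsf d(G_{T,r})=\mathsf d(G)$.

For $w\in\Lambda$, the oscillation $\osc_wG_{T,r}$ vanishes if $w\in S_r$, and it is at most $\gamma$ if $w\notin S_{r+1}$. The remaining case $w\in S_{r+1}\setminus S_r$ occurs for at most one $r$, and then the oscillation is at most $\varphi(G)\leq1$. If $v\notin S_N$, we also have $\osc_vG_{T,r}\leq\gamma$ for all $r<N$. Consequently,
\[
 G_T\coloneqq\I(v\notin S_N)\,\frac1N\sum_{r=0}^{N-1}G_{T,r}
\]
has oscillation at most $\gamma+1/N$ at every site of $\Lambda\cup\{v\}$. Lemma~\ref{lem-reveal} gives $\mathbf P(v\notin S_N)|\mathsf d(G)|\leq\delta/2$. As $|\mathsf d(G)|\leq1$,
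\begin{equation}\label{layer-bound}
 |\mathsf d(G)|\leq\delta/2+\mathbf P(v\in S_N).
\end{equation}

\smallskip\noindent\textit{Step 2.}\quad We bound the vector $\beta_r(u)\coloneqq\mathbf P(u\in S_r)$. Fix $m\geq1$, and iterate Lemma~\ref{lem-step} starting from $\varphi_u(G;\Lambda_r)$. Stop when a site of $S_r$ is reached, or after $m$ steps, and bound the remaining influence by one. Each step removes the current site from the free set, so the resulting paths are self-avoiding. The sites of $\Lambda_r$ outside $S_r$ belong to $T$. Since $\sum_{\ell=0}^mP^\ell\leq Q^m$, we obtain
\[
 \varphi_u(G;\Lambda_r)\leq\{Q^m(o+\mathbf 1_{S_r})\}(u)
 +\sum_{\substack{u_1,\ldots,u_m\in T\\ \text{distinct}}}P_{uu_1}P_{u_1u_2}\cdots P_{u_{m-1}u_m}.
\]
The last sum has mean at most $(\theta K_1)^m=2^{-m}$. By Markov's inequality,
\begin{equation}\label{layer-recursion}
 \beta_{r+1}\leq\frac2\gamma\{Q^m(o+\beta_r)+2^{-m}\}\qquad\text{for every }m\geq1.
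\end{equation}

We claim that for all $r$ and $\delta'>0$ there are $m'$ and $L'$, depending only on $K_1,\gamma,r,\delta'$, such that $\beta_r\leq\delta'+L'Q^{m'}o$. This is trivial for $r=0$. To pass from $r$ to $r+1$, first choose $m$ with $2^{1-m}/\gamma\leq\delta'/2$. Then apply the claim for $r$ with an error $\delta''$ so small that $2(1+K_1)^m\delta''/\gamma\leq\delta'/2$. Inserting the result in \eqref{layer-recursion} proves the claim for $r+1$, because the powers of $Q$ increase entrywise. The case $r=N$, $\delta'=\delta/2$, together with \eqref{layer-bound}, proves the proposition.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop-partition}]
Let $C_2\geq1$ be the constant in Lemma~\ref{lem-insertion}. Take $m$ and $L$ from Proposition~\ref{prop-localization} with error $\delta/(2C_2)$. The matrix $Q^{m+1}$ is symmetric, with row sums at most $(1+K_1)^{m+1}$. Following \citet{L1966}, choose a partition into $M$ classes, possibly empty, that minimizes the total $Q^{m+1}$-weight of the pairs of distinct sites in a common class. Moving one site cannot lower this weight, so
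\begin{equation}\label{lovasz}
 \sum_{w\in V_\nu\setminus\{v\}}(Q^{m+1})_{vw}\leq\frac{(1+K_1)^{m+1}}M,\qquad v\in V_\nu.
\end{equation}

The sum in the proposition equals $\E_\Lambda^\xi G-\E_\Lambda^{\xi'}G$, where $G=\sum_{w\in V_\nu\setminus\{v\}}\sum_bs_{(w,b)}h_{(w,b)}$ for suitable signs. By Lemma~\ref{lem-insertion}, $\varphi(G)\leq C_2$. Also
\[
 \osc_uh_{(w,b)}\leq4e^{2K}\I(u\neq w)\sum_{A\ni u,w}\|J_A\|_\infty\leq2Q_{uw},
\]
so $\osc_uG\leq2q\sum_{w\in V_\nu\setminus\{v\}}Q_{uw}$. Apply Proposition~\ref{prop-localization} to $G/C_2$ and use \eqref{lovasz}. This bounds the sum by $\delta/2+2qL(1+K_1)^{m+1}/M$, which is at most $\delta$ for large $M$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem-small}]
Put $C_0=\exp(2^ke^{2K+2})$, and let $\|U\|\leq1$ and $\|z\|_\infty\leq(3qC_0)^{-1}$. Define
\[
 \Xi(\Lambda,\xi)\coloneqq\sum_{\sigma=\xi\text{ off }\Lambda}e^{H_{J+U}(\sigma)}
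 \prod_{w\in\Lambda:\,\sigma_w\neq0}z_{(w,\sigma_w)}.
\]
We show by induction on $\#\Lambda$ that $\Xi(\Lambda,\xi)\neq0$, and that $|\Xi(\Lambda,\xi')/\Xi(\Lambda,\xi)|\leq C_0$ when $\xi,\xi'$ differ at one site $v\notin\Lambda$.

Clearly $\Xi(\varnothing,\xi)\neq0$. For $w\in\Lambda$,
\[
 \Xi(\Lambda,\xi)=\Xi(\Lambda\setminus\{w\},\xi^{w,0})+\sum_{b\geq1}z_{(w,b)}\Xi(\Lambda\setminus\{w\},\xi^{w,b}).
\]
By induction, the moduli of the terms with $b\geq1$ add up to at most a third of the modulus of the first term. Hence $\Xi(\Lambda,\xi)\neq0$, and the normalized complex measure has a marginal at $w$ of $\ell^1$ norm at most $(4/3)/(2/3)=2$. The same holds for all subsets of $\Lambda$. Conditioning on one site after another, we see that the marginal on $m$ sites has $\ell^1$ norm at most $2^m$.

The ratio $\Xi(\Lambda,\xi')/\Xi(\Lambda,\xi)$ is the mean, under this measure, of a product $\prod_{A\ni v}(1+g_A)$. Here $g_A$ depends only on $\sigma_A$, and $\sum_{A\ni v}\|g_A\|_\infty\leq e^{2K+2}$. Expanding the product bounds the ratio by $\prod_{A\ni v}(1+2^k\|g_A\|_\infty)\leq C_0$. This completes the induction.

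Now $\cZ^\tau=\Xi(\Lambda,\tau)$, where $\Lambda$ is the set of empty sites of $\tau$. Thus $\cZ^\tau\neq0$ and $|R_j^\tau|\leq3C_0/2$. The Schwarz lemma, applied on complex lines through the origin, gives $\rho_0$-regularity for a small $\rho_0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop-continuation}]
We may assume $\rho\leq1$. Split a complex increment of the parameters as $(y,\zeta)$. Here $y\in\mathbb C^{\cP'}$ is added to the activities in $\cP'$, while $\zeta$ consists of $U$ and the increments of the other activities. Let $\|\zeta\|$ be the larger of the norms of its two parts. We evaluate $\cZ$, $R$ and $\Psi$ at $z+t\mathbf 1_{\cP'}$ plus this increment, for $0\leq t\leq1$. On these functions $\partial_t=\sum_{l\in\cP'}\partial_l$. Put
\[
 \bar R_i^\tau(t)\coloneqq R_i^\tau(t,0,0),\qquad d_i^\tau\coloneqq R_i^\tau-\bar R_i^\tau.
\]
For $i\in\cP'$ vacant in $\tau$, let $\Psi_i^\tau\in\mathbb C^{\cP'}$ have entries $\Psi_{ij}^\tau$, with those at the site of $i$ replaced by zero.

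\smallskip\noindent\textit{Step 1.}\quad We choose the domains. At $t=0$ and $\|y\|_\infty,\|\zeta\|\leq\rho$, we have $|d_i^\tau|\leq1/(4\kappa)$. By \eqref{real-bounds}, $|R_i^\tau|\geq1/(2\kappa)$ there for vacant $i$. Cauchy's estimate in directions with unimodular entries gives $\sum_{j\in\cP'}|\partial_jR_i^\tau|\leq2/\rho$ on the polydisc of half the radius. By \eqref{derivative}, $\|\Psi_i^\tau\|_1\leq4\kappa/\rho$ on that polydisc. The Schwarz lemma and \eqref{weak} now provide $\rho_1\in(0,\rho/2]$, depending only on $\rho$ and $\kappa$, such that
\begin{equation}\label{initial}
 \|\Psi_i^\tau(0,y,\zeta)\|_1\leq\frac{e^{-8\kappa}}2,\qquad
 |d_i^\tau(0,0,\zeta)|\leq\frac{\|\zeta\|}\rho
 \qquad\text{for }\|y\|_\infty,\|\zeta\|\leq\rho_1.
\end{equation}
Define
\[
 \rho'\coloneqq\rho\rho_1e^{-26\kappa^3},\qquad
 \varrho(t)\coloneqq\rho_1e^{-14\kappa^3t},\qquad
 \cD_t\coloneqq\{\|y\|_\infty\leq\varrho(t),\ \|\zeta\|\leq\rho'\}.
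\]
Call $t_*\in[0,1]$ \emph{good} if, for all $t\leq t_*$ and everywhere on $\cD_t$, no $\cZ^\tau$ vanishes and
\begin{equation}\label{bootstrap}
 |d_i^\tau|\leq\frac1{2\kappa}\quad(i\in\cP),\qquad
 \|\Psi_i^\tau\|_1\leq1\quad(i\in\cP'\text{ vacant in }\tau).
\end{equation}
The time $0$ is good. In Steps 2 and 3, $t_*$ is good and $t\leq t_*$.

\smallskip\noindent\textit{Step 2.}\quad We derive the evolution equations. For $l\in\cP'$ vacant in $\tau$, put $v_l^\tau\coloneqq1-\bar R_l^\tau/R_l^\tau$, and put $v_l^\tau\coloneqq0$ otherwise. By \eqref{real-bounds} and \eqref{bootstrap}, the moduli of the ratios $R_j^\tau$ at one site sum to at most $2\kappa$, and
\begin{equation}\label{speed}
 |1-v_l^\tau|\leq2,\qquad|v_l^\tau|\leq2\kappa|d_l^\tau|.
\end{equation}
If $j$ is at the site of $i$, then $\Psi_{ij}^\tau=-R_j^\tau$. So for vacant $i\in\cP'$, using \eqref{derivative},
\begin{equation}\label{gradient}
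 \sum_{j\in\cP'}|\Psi_{ij}^\tau|\leq3\kappa,\qquad
 \sum_{j\in\cP'}|\partial_jR_i^\tau|\leq6\kappa^2.
\end{equation}

In $\partial_tR_i^\tau=\sum_l\partial_lR_i^\tau$ only vacant $l$ contribute. Split each term as $(1-v_l^\tau)\partial_lR_i^\tau+v_l^\tau\partial_lR_i^\tau$, and apply \eqref{derivative} to the first part. Subtracting the same identity at $(y,\zeta)=0$, where $v^\tau=0$, we get for every $i\in\cP$
\begin{equation}\label{eq-d}
 \partial_td_i^\tau=\sum_l\bar R_l^\tau(d_i^{\tau+l}-d_i^\tau)+\sum_lv_l^\tau\partial_ld_i^\tau,
\end{equation}
where $l$ runs over the particles of $\cP'$ vacant in $\tau$.

Next let $i\in\cP'$ be vacant in $\tau$, and let $j\in\cP'$ be at another site. By \eqref{derivative},
\[
 \partial_l\Psi_{ij}^\tau=
 \begin{cases}
 R_l^{\tau+i}(\Psi_{ij}^{\tau+l}-\Psi_{ij}^\tau)+\Psi_{il}^\tau\Psi_{lj}^\tau,&l\text{ vacant in }\tau+i,\\
 \Psi_{il}^\tau\Psi_{lj}^\tau,&l\text{ at the site of }i,
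 \end{cases}
\]
and the derivative vanishes for all other $l$. The same splitting, now with $v^{\tau+i}$, gives
\begin{equation}\label{eq-psi}
 \partial_t\Psi_i^\tau=\sum_l\bar R_l^{\tau+i}(\Psi_i^{\tau+l}-\Psi_i^\tau)
 +\sum_lv_l^{\tau+i}\partial_l\Psi_i^\tau+g_i^\tau,
\end{equation}
where $l$ runs over the particles of $\cP'$ vacant in $\tau+i$. The entries of $g_i^\tau$ away from the site of $i$ are $\sum_l(1-v_l^{\tau+i})\Psi_{il}^\tau\Psi_{lj}^\tau$, summed over $l\in\cP'$ vacant in $\tau$, and its other entries are zero.

Let $a(t)$ be the maximum of $\|\Psi_i^\tau\|_1$ over $\tau$, $i$ and $\cD_t$. The particles $l$ at the site of $i$ contribute at most $2\kappa\,a(t)$ to $\|g_i^\tau\|_1$. By \eqref{speed} and \eqref{gradient}, the others contribute at most $2a(t)\cdot3\kappa$. Hence
\begin{equation}\label{source}
 \|g_i^\tau\|_1\leq8\kappa\,a(t).
\end{equation}

\smallskip\noindent\textit{Step 3.}\quad We apply a maximum principle. Consider finitely many smooth functions $f^\omega(t,y,\zeta)$ with values in a normed space, holomorphic in $y$, such that
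\[
 \partial_tf^\omega=\sum_{\omega'}\alpha^{\omega\omega'}(f^{\omega'}-f^\omega)+\sum_lv_l^\omega\partial_lf^\omega+g^\omega,
 \qquad\alpha^{\omega\omega'}\geq0,\quad\|v^\omega\|_\infty\leq14\kappa^3\varrho(t).
\]
Let $N(t)$ be the maximum of $\|f^\omega\|$ over $\omega$ and $\cD_t$, attained at $(\omega,y,\zeta)$. For small $h>0$, the point $(y+hv^\omega,\zeta)$ lies in $\cD_{t-h}$, and
\[
 f^\omega(t-h,y+hv^\omega,\zeta)
 =\Bigl(1+h\sum_{\omega'}\alpha^{\omega\omega'}\Bigr)f^\omega
 -h\sum_{\omega'}\alpha^{\omega\omega'}f^{\omega'}-hg^\omega+o(h),
\]
with the right side evaluated at $(t,y,\zeta)$. The triangle inequality gives
\begin{equation}\label{max-principle}
 N(t)-N(t-h)\leq h\|g^\omega(t,y,\zeta)\|+o(h).
\end{equation}
If all $v^\omega$ vanish, the same holds for the maximum over $\cD_t\cap\{y=0\}$.

First let $b(t)$ be the maximum of $|d_i^\tau(t,0,\zeta)|$ over $\tau$, $i\in\cP'$ and $\|\zeta\|\leq\rho'$. At $y=0$, treat the last sum in \eqref{eq-d} as a source term. By \eqref{speed} and \eqref{gradient}, it is at most $12\kappa^3b(t)$ in modulus. So \eqref{max-principle} and \eqref{initial} give
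\[
 b(t)\leq e^{12\kappa^3}\rho'/\rho=\varrho(1)\leq\varrho(t).
\]
Using \eqref{gradient} again, we find $|d_l^\tau|\leq b(t)+6\kappa^2\varrho(t)\leq7\kappa^2\varrho(t)$ on $\cD_t$ for $l\in\cP'$. Hence $\|v^\tau\|_\infty\leq14\kappa^3\varrho(t)$ on $\cD_t$ for every $\tau$.

The maximum principle therefore applies on $\cD_t$ to \eqref{eq-d}, with no source, and to \eqref{eq-psi}, with the source \eqref{source}. It yields
\begin{equation}\label{improved}
 |d_i^\tau|\leq\frac1{4\kappa}\quad\text{on }\cD_t\text{ for all }i\in\cP,\qquad
 a(t)\leq e^{8\kappa}a(0)\leq\frac12.
\end{equation}

\smallskip\noindent\textit{Step 4.}\quad Let $t_*$ be the supremum of the good times. At good times $|\cZ^\tau|\geq|\cZ^{\tau+j}|/(2\kappa)$ for every vacant $j$. If $\tau$ has no empty site, then $\cZ^\tau=e^{H_{J+U}(\tau)}$. Thus all $|\cZ^\tau|$ are bounded below, for the given finite system, uniformly over good times $t$ and over $\cD_t$. The sets $\cD_t$ decrease, so by continuity $t_*$ is good. By Step 3, the bounds \eqref{improved} hold at $t_*$. They are strictly stronger than \eqref{bootstrap}, and $\cD_{t_*}$ is compact, so times slightly larger than $t_*$ would also be good if $t_*<1$. Hence $t_*=1$. Since $\rho'\leq\varrho(1)$, the first bound in \eqref{improved} shows that $z+\mathbf 1_{\cP'}$ is $\rho'$-regular.
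\end{proof}

\begin{proof}[Proof of Proposition \ref{prop-tilt}]
The constants in this proof are absolute. The cumulant bound is Cauchy's estimate for $\psi'''$. On $|z|\leq\Delta$ we have
\[
 |\psi''(z)-1|\leq\frac{|z|}\Delta,\qquad
 |\psi'(z)-z|\leq\frac{|z|^2}{2\Delta},\qquad
 \Bigl|\psi(z)-\frac{z^2}2\Bigr|\leq\frac{|z|^3}{6\Delta}.
\]
For complex $|x|\leq\Delta/4$, the map $z\mapsto x+z-\psi'(z)$ is a contraction of the disc $|z|\leq\Delta/2$, and it preserves $|z|\leq2|x|$. Its fixed point $\lambda$ is holomorphic in $x$. The formula $\Theta(x)=\psi(\lambda)-\lambda^2/2+(\lambda-x)^2/2$ then gives the assertions about $\Theta$.

Now let $0\leq x\leq\Delta/4$. Then $2x/3\leq\lambda\leq2x$ and $b^2\coloneqq\psi''(\lambda)\in[1/2,3/2]$. Let $\p_\lambda$ have density $e^{\lambda W-\psi(\lambda)}$, and put $Y=(W-x)/b$. For $|t|\leq b\Delta/2$, Taylor's formula gives
\[
 \E_\lambda e^{itY}=e^{-t^2/2+r(t)},\qquad|r(t)|\leq\frac{|t|^3}{6b^3\Delta}\leq\frac{t^2}6.
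\]
Hence $|\E_\lambda e^{itY}-e^{-t^2/2}|\leq C|t|^3e^{-t^2/3}/\Delta$ in this range. Esseen's smoothing inequality yields $\sup_y|\p_\lambda(Y\leq y)-\Phi(y)|\leq C/\Delta$. The case $x=0$ is the Berry--Esseen bound in \eqref{cumulant-BE}.

Put $\mathsf M(y)=e^{y^2/2}\{1-\Phi(y)\}=\int_0^\infty e^{-yt}\,d\Phi(t)$. Undoing the tilt and integrating by parts, we get
\[
 \p(W>x)=e^{\psi(\lambda)-\lambda x}\,\E_\lambda\{e^{-\lambda bY}\I(Y>0)\}
 =e^{\psi(\lambda)-\lambda x}\{\mathsf M(\lambda b)+O(1/\Delta)\}.
\]
For $y\geq0$ we have $\mathsf M(y)\geq c/(1+y)$ and $|\mathsf M'(y)|\leq C/(1+y)^2$. Since $\lambda b\geq x/3$ and $|\lambda b-x|\leq Cx^2/\Delta$, it follows that $\mathsf M(\lambda b)=\mathsf M(x)+O(1/\Delta)$. Dividing by $1-\Phi(x)=e^{-x^2/2}\mathsf M(x)$ proves \eqref{cramer}.
\end{proof}

\end{document}
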